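\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E^2}
\newcommand{\U}{\mathcal U}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title[Matrix models and restrictions on the index]{Matrix models of the symmetric enveloping algebra and restrictions on the Jones index}
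\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Popa has conjectured that the index of an irreducible hyperfinite subfactor is the squared norm of a bipartite graph. We show that these numbers are exactly the indices allowed by an approximation property of the symmetric enveloping algebra. A number $d \geq 4$ is the squared norm of a graph if and only if it is the index of an irreducible subfactor $N \subset M$ for which $M \boxtimes M^{op}$ embeds in a matrix ultraproduct with $M$ having spectral gap. As an application, the conjectured restriction holds for every extremal subfactor of a property (T) factor whose symmetric enveloping algebra is Connes embeddable. We do not settle the hyperfinite case, but show that it would follow from the failure of Connes embeddability for one explicit family of factors.
\end{abstract}

\maketitle

\section*{Introduction}

Let $N \subset M$ be an inclusion of $II_1$ factors. If its index is less than $4$, then it is the squared norm of a bipartite graph, and hence has the form $4\cos^2(\pi/n)$ \cite{jon,ghj}. The set $\EE$ of squared norms of bipartite graphs has gaps above $4$ as well. It contains $[2+\sqrt5,\infty)$, but only countably many smaller numbers, and none in the interval $(4,4.026)$. These gaps are invisible to the standard invariant, since Popa \cite{pop93} has constructed an irreducible subfactor of every index $d \geq 4$. They are expected to reappear when the factors can be approximated by matrices. In particular, Popa has conjectured that every irreducible finite-index subfactor of the hyperfinite factor $R$ has index in $\EE$ (see \cite{pop23}, and \cite{sch,bc} for examples).

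The passage from an index to a graph is closely tied to the \emph{symmetric enveloping algebra} $M \boxtimes M^{op}$, which Popa \cite{pop94,pop99} introduced as a generalization of Ocneanu's asymptotic inclusion \cite{ocn}. For the subfactors of Guionnet, Jones and Shlyakhtenko \cite{gjs} this algebra has a diagrammatic description \cite{cjs}, and in finite depth Curran \cite{cur} has computed the planar algebra of $M \otimes M^{op} \subset M \boxtimes M^{op}$. Popa proved that this inclusion is co-amenable exactly when the index of $N\subset M$ is the squared norm of its principal graph. More recently \cite{pop23}, he proved that the index lies in $\EE$ if the subfactor is extremal and \emph{weakly amenable}, meaning that it is the range of a norm one projection from a suitable inclusion of atomic algebras. In both results a graph is part of the hypothesis.

In this paper we obtain $\EE$ from a hypothesis in which no graph is given, and we show that nothing smaller can be obtained from it. Call an embedding of $M \boxtimes M^{op}$ into a tracial ultraproduct of matrix algebras an \emph{expanding model} if $M$ has spectral gap in the ultraproduct. Our main result, Theorem \ref{main}, is that \emph{a number $d \geq 4$ belongs to $\EE$ if and only if it is the index of an irreducible subfactor whose symmetric enveloping algebra has an expanding model.} For $d \in \EE$ one can use Popa's subfactor of index $d$, which has Temperley--Lieb standard invariant.

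If $M$ has property (T), then every matrix model is expanding. It follows that \emph{if $N \subset M$ is extremal, $M$ has property (T) and $M \boxtimes M^{op}$ is Connes embeddable, then $[M:N] \in \EE$} (Corollary \ref{rigid}). Previously it was known that a given property (T) factor has only countably many indices \cite{pop86}, and that the indices are integers for special families such as the factors of certain wreath-like product groups \cite{cios,cl}. Corollary \ref{rigid} uses no structural information about $M$.

The proof of the restriction rests on a recent theorem of Alekseev, Liu and Thom \cite{alt}: in a matrix ultraproduct, the commutant of a tuple with spectral gap is an ultraproduct of finite-dimensional algebras. Such commutants are the key to the construction of non-hyperlinear groups in \cite{thom,alt}. We apply the theorem to the commutants of $N$ and $M$, which produces a sequence of inclusion graphs. The copy of $M^{op}$ is then used to find subgraphs of the right norm. This last step is close in spirit to the entropy estimates of Pimsner and Popa \cite{pp}, and to \cite{pop23}. The converse uses random matrices attached to a graph, an idea taken from \cite{gjs}.

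Our methods do not prove Popa's conjecture, since $R$ never has spectral gap. We do show that if $d \geq 4$ is the index of an irreducible hyperfinite subfactor, then the symmetric enveloping algebra of Popa's subfactor of index $d$ has some matrix model. So the conjecture would follow if the word ``expanding'' could be removed from our main result for this one family.

Section 1 collects definitions and the results we need from the literature. Section 2 concerns inclusions of finite-dimensional algebras and their ultraproducts. In Section 3 we prove the restriction on the index. In Section 4 we construct expanding models and deduce the main theorem. Hyperfinite subfactors are discussed in Section 5.

\section{Background and preliminaries}

Von Neumann algebras carry a faithful normal tracial state $\tau$. Embeddings are unital and trace-preserving, and $E_P$ denotes the trace-preserving conditional expectation onto $P$. We will often use that $E_{P' \cap W}(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{uxu^* : u \in U(P)\}$, for $P \subset W$ and $x \in W$.

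\medskip
\noindent\textbf{Norms of graphs:}
The norm of a bipartite graph is the operator norm of its matrix of edge multiplicities. Let $\EE$ be the set of finite values of $\|\Lambda\|^2$, where $\Lambda$ is a finite or infinite bipartite graph. This set is closed, and each of its points is a limit of values given by finite connected graphs (see \cite{ghj,pop23}).

\medskip
\noindent\textbf{Subfactors:}
Let $N \subset M$ be an inclusion of $II_1$ factors of index $d<\infty$. We write $M = M_0 \subset M_1 \subset M_2 \subset \dotsb \subset M_\infty$ for the Jones tower, $e_k \in M_k$ for the Jones projections, and $e = e_1$. A \emph{basis} is a finite family $m_i \in M$ such that $x = \sum m_i E_N(m_i^*x)$ for all $x \in M$, or equivalently $\sum m_i e m_i^* = 1$. It satisfies $\sum m_i m_i^* = d$. If the inclusion is \emph{extremal} then we also have \cite{pp}
\begin{equation}\label{extremal}
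E_{N' \cap M}\Bigl(\sum m_i^* m_i\Bigr) = d, \qquad E_{M' \cap M_1}(e) = d^{-1}.
\end{equation}
Irreducible inclusions are extremal, and extremality is preserved by the upward and downward basic constructions.

\medskip
\noindent\textbf{The symmetric enveloping algebra:}
Let $N \subset M$ be extremal. A \emph{symmetric pair} in a tracial von Neumann algebra $W$ consists of commuting copies of $M$ and $M^{op}$, together with a projection $e \in W$, such that $\langle M,e\rangle$ and $\langle M^{op},e\rangle$ are the basic constructions of $N \subset M$ and $N^{op} \subset M^{op}$. The symmetric enveloping algebra $M \boxtimes M^{op}$ is a $II_1$ factor generated by a symmetric pair \cite{pop94,pop99}. We will need the following form of Popa's uniqueness argument.

\begin{lemma}\label{unique}
Suppose that $M' \cap M_k = \alg(1,e_2,\dotsc,e_k)$ for all $k$. Then every symmetric pair generates a copy of $M \boxtimes M^{op}$.
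\end{lemma}

\begin{proof}
We must show that the trace of a word in $M$, $M^{op}$ and $e$ does not depend on $W$. In this proof, products of subspaces denote linear spans. Fix a tunnel $M^{op} = P_0 \supset P_1 = N^{op} \supset P_2 \supset \dotsb$. It has Jones projections $e_{j+1} \in P_{j-1} \cap P_{j+1}'$ for $j \geq 1$, with $P_{j-1} = P_j e_{j+1} P_j$.

Set $e_1 = e$. Then the $e_j$ satisfy the Temperley--Lieb relations. The algebra $M_k = \alg(M,e_1,\dotsc,e_k)$ commutes with $P_k$, and in particular $e_{k+1}$ commutes with $M_{k-1}$. It follows by induction that $e_{k+1}$ implements the expectation of $M_k$ onto $M_{k-1}$ and that $1 \in M_ke_{k+1}M_k$. So $(M_k)$ is a copy of the Jones tower.

By induction we also have $P_0 = P_1 e_2 \dotsm e_{k+1} P_k$ for $k \geq 1$. Hence
\[
e P_0 M_k = P_1\, e_1 e_2 \dotsm e_{k+1} M_k P_k \subset P_0 M_{k+1} P_0 .
\]
So every word can be rewritten, independently of $W$, as a sum of terms $yxy'$ with $y,y' \in M^{op}$ and $x \in M_k$. Averaging over $U(M)$ gives $\tau(yxy') = \tau(y'y\,E_{M' \cap M_k}(x))$. By assumption $E_{M' \cap M_k}(x)$ lies in the factor $M^{op}$, so this number is determined.
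\end{proof}

\noindent\textbf{Popa's subfactors:}
Throughout the paper $G = SL_3(\Z)$ and $Q = L(G)$. Let $d \geq 4$, and let $e_1,e_2,\dotsc$ be Jones projections with parameter $d^{-1}$, equipped with the Markov trace. The algebras $R_1 = \{e_1,e_2,\dotsc\}''$ and $R_2 = \{e_2,e_3,\dotsc\}''$ are factors \cite{jon}. The following is proved in \cite{pop93}, see also \cite{pop95}.

\begin{theorem}\label{popa}
There is an irreducible inclusion of $II_1$ factors $N \subset M$ of index $d$, with Jones projections $e_1,e_2,\dotsc$, such that:
\begin{enumerate}
\item $M_\infty = (Q \otimes R_2) *_{R_2} R_1$;
\item $Q \subset M$, and no proper von Neumann subalgebra of $M$ containing $Q$ is invariant under $E_N$;
\item $M' \cap M_k = \alg(1,e_2,\dotsc,e_k)$ for all $k$. \qed
\end{enumerate}
\end{theorem}

We call this \emph{Popa's subfactor of index $d$}, and write $S_d$ for its symmetric enveloping algebra.

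\medskip
\noindent\textbf{Matrix models:}
Let $\omega$ be a free ultrafilter on $\mathbb N$. A \emph{matrix model} of a tracial von Neumann algebra is an embedding into a tracial ultraproduct $\U = \prod_\omega M_{k_n}(\C)$. The algebra is \emph{Connes embeddable} if it has a matrix model. A subalgebra of $\U$ is \emph{internal} if it has the form $\prod_\omega A_n$ for unital $*$-subalgebras $A_n \subset M_{k_n}(\C)$.

\begin{definition}
A von Neumann subalgebra $P \subset \U$ has \emph{spectral gap} if there are a finite set $F \subset P$ and a constant $\kappa$ such that
\[
\|x - E_{P' \cap \U}(x)\|_2 \leq \kappa \sum_{y \in F} \|[y,x]\|_2 \qquad \text{for all } x \in \U .
\]
A matrix model of $M \boxtimes M^{op}$ is \emph{expanding} if the image of $M$ has spectral gap.
\end{definition}

By \cite[Proposition 1]{cj}, applied to the bimodule $L^2(\U)$, a $II_1$ factor with property (T) has spectral gap in each of its matrix models.

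In the definition we may take $F$ to consist of unitaries. Then $F' \cap \U = P' \cap \U$, and the operator $\sum_{u \in F}(2 - \mathrm{Ad}\,u - \mathrm{Ad}\,u^*)$ is bounded below on the orthogonal complement of this commutant in $L^2(\U)$. Alekseev, Liu and Thom prove that the commutant of any finite unitary tuple with this property is internal \cite[Theorem B]{alt}. So we have:

\begin{theorem}\label{alt}
If $P \subset \U$ has spectral gap, then $P' \cap \U$ is internal. \qed
\end{theorem}

\section{Finite-dimensional inclusions}

In this section we attach a positive element $h$ to an inclusion of finite-dimensional algebras, and use it to recognize graph norms in an ultraproduct.

Let $A \subset B$ be finite-dimensional, with inclusion matrix $\Lambda = (\Lambda_{kl})$ and an arbitrary faithful tracial state $\tau$. Let $a_k$ and $b_l$ be the sizes of the simple summands of $A$ and $B$, and let $s_k$ and $t_l$ be the traces of their minimal projections. Thus $b = \Lambda^t a$ and $s = \Lambda t$. Let $z_{kl}$ be the product of the $k$-th minimal central projection of $A$ and the $l$-th minimal central projection of $B$, so that $\tau(z_{kl}) = \Lambda_{kl}a_kt_l$. Define
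\[
h = \sum_{k,l} h_{kl}z_{kl}, \qquad h_{kl} = \frac{s_k b_l}{a_k t_l}.
\]
Then $h$ belongs to the center of $A' \cap B$, and $h \geq 1$. These ratios also occur in the computation of relative entropy in \cite{pp}. Integrals below are with respect to Haar measure on $U(B)$.

\begin{lemma}\label{haar}
For $x \in B$ we have
\[
\int \|E_A(u^*x)\|_2^2\,du = \tau(xh^{-1}x^*).
\]
Equivalently, $\int ue_Au^*\,du$ is the operator of right multiplication by $h^{-1}$ on $L^2(B)$.
\end{lemma}

\begin{proof}
Let $c$ be the central element of $B$ with values $t_l/b_l$. By the orthogonality relations, $\int |\tau(u^*y)|^2\,du = \tau(cyy^*)$ for $y \in B$. Let $f$ run over the matrix units of $A$, normalized in $L^2$. Then $\sum_f ff^*$ is the central element of $A$ with values $a_k/s_k$, so $c\sum_f ff^* = h^{-1}$. Therefore
\[
\int \|E_A(u^*x)\|_2^2\,du = \sum_f \int |\tau(u^*xf)|^2\,du = \sum_f \tau(cxff^*x^*) = \tau(xh^{-1}x^*). \qedhere
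\]
\end{proof}

\begin{lemma}\label{schur}
Let $0<\alpha<\beta$, and let $z$ be the spectral projection of $h$ for $[\alpha^2,\beta^2]$. Let $\Gamma$ be the subgraph of $\Lambda$ consisting of the edges with $h_{kl} \in [\alpha^2,\beta^2]$. Then $\alpha\tau(z) \leq \|\Gamma\| \leq \beta$.
\end{lemma}

\begin{proof}
Consider the unit vectors $\xi_k = (a_ks_k)^{1/2}$ and $\eta_l = (b_lt_l)^{1/2}$. We have
\[
\Lambda_{kl}\xi_k\eta_l = \tau(z_{kl})h_{kl}^{1/2}, \qquad \sum_l \tau(z_{kl}) = \xi_k^2, \qquad \sum_k \tau(z_{kl}) = \eta_l^2 .
\]
The first identity gives $\langle \Gamma\eta,\xi\rangle \geq \alpha\tau(z)$. Together with the other two it gives $\Gamma\eta \leq \beta\xi$ and $\Gamma^t\xi \leq \beta\eta$ entrywise. So $\|\Gamma\| \leq \beta$ by the Schur test.
\end{proof}

\begin{proposition}\label{graphnorm}
Let $\bA \subset \bB$ be the tracial ultraproduct of a sequence of finite-dimensional inclusions $A_n \subset B_n$, and let $d \geq 1$. Suppose that there is a nonzero projection $e \in \bB$ such that:
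\begin{enumerate}
\item $\|ex\|_2^2 = d\,\|E_\bA(ex)\|_2^2$ for all $x \in \bB$;
\item $E_{\bA' \cap \bB}(e)$ is a scalar.
\end{enumerate}
Then $d \in \EE$.
\end{proposition}

\begin{proof}
Represent $e$ by projections $p_n \in B_n$. Let $h_n$ be the element attached to $A_n \subset B_n$, and let $z_n$ be any spectral projection of $h_n$. Condition (1) applies to $x = (u_nz_n)$ for every sequence of unitaries $u_n \in B_n$. Hence
\begin{equation}\label{uniform}
\lim_\omega \sup_{u \in U(B_n)} \Bigl|\, \|p_nuz_n\|_2^2 - d\,\|E_{A_n}(p_nuz_n)\|_2^2 \,\Bigr| = 0 .
\end{equation}
We integrate the two terms over $u$. The first gives $\tau(p_nE_{Z(B_n)}(z_n))$. Since $z_n$ commutes with $A_n$, we have
\[
E_{A_n}(p_nuz_n)^* = E_{A_n}(z_nu^*p_n) = E_{A_n}(u^*p_nz_n).
\]
So by Lemma \ref{haar} the second term gives $d\,\tau(p_nz_nh_n^{-1})$.

The bounded sequences $E_{Z(B_n)}(z_n)$ and $z_nh_n^{-1}$ define elements of $\bA' \cap \bB$. By (2), the two integrals converge along $\omega$ to $\tau(e)\lim_\omega\tau(z_n)$ and $d\,\tau(e)\lim_\omega\tau(z_nh_n^{-1})$. Thus \eqref{uniform} implies
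\[
\lim_\omega \tau\bigl(z_n(1 - d\,h_n^{-1})\bigr) = 0 .
\]

Let $\delta = d^{1/2}$ and $0<\varepsilon<1$. Apply this identity to the spectral projections for $h_n > (\delta+\varepsilon)^2$, and then to those for $h_n < (\delta-\varepsilon)^2$. In each case $1 - d\,h_n^{-1}$ has constant sign and is bounded away from $0$ on $z_n$, so $\tau(z_n) \to 0$. Lemma \ref{schur} now provides finite graphs $\Gamma_n$ with
\[
\delta - \varepsilon \leq \lim_\omega \|\Gamma_n\| \leq \delta+\varepsilon .
\]
Since $\varepsilon$ is arbitrary and $\EE$ is closed, $d \in \EE$.
\end{proof}

Theorem \ref{alt} will give us internal algebras whose coordinates need not be nested. This can be repaired by Christensen's averaging argument \cite{chr}; compare the treatment of inclusions of internal algebras in \cite{thom}.

\begin{lemma}\label{align}
Let $\bA \subset \bB$ be internal subalgebras of $\U$. Then $\bA \subset \bB$ is isomorphic to a tracial ultraproduct of finite-dimensional inclusions.
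\end{lemma}

\begin{proof}
Write $\bA = \prod_\omega A_n$ and $\bB = \prod_\omega B_n$. Since $\bA \subset \bB$, the numbers
\[
\varepsilon_n = \sup_{u \in U(A_n)}\|u - E_{B_n}(u)\|_2
\]
tend to $0$ along $\omega$. Let $C_n$ be the basic construction of $B_n \subset M_{k_n}(\C)$, with Jones projection $p_n$ and trace $\Tr(xp_ny) = \tau(xy)$. For $u \in U(A_n)$ we have
\[
\|up_nu^* - p_n\|_{2,\Tr}^2 = 2 - 2\|E_{B_n}(u)\|_2^2 \leq 2\varepsilon_n^2 .
\]
Let $y_n \in A_n' \cap C_n$ be the average of $up_nu^*$ over $U(A_n)$, and let $f_n$ be its spectral projection for $[1/2,1]$. No projection is closer to $y_n$ than $f_n$ is, so $\|f_n - p_n\|_{2,\Tr} \leq 2\sqrt2\,\varepsilon_n$. In particular $\Tr(f_n) \to 1$.

Consider the finite-dimensional inclusions $A_nf_n \subset f_nC_nf_n$, with the normalized restriction of $\Tr$. The map $x \mapsto xp_n$ is a trace-preserving isomorphism of $B_n$ onto $p_nC_np_n$. Since $\|f_n-p_n\|_{2,\Tr} \to 0$, the map $\theta((x_n)) = (f_nx_np_nf_n)$ is a trace-preserving isomorphism of $\bB$ onto $\prod_\omega f_nC_nf_n$. Its inverse is compression by $p_n$.

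Let $(a_n) \in \bA$ with $a_n \in A_n$. Its image under $\theta$ is represented by $f_nE_{B_n}(a_n)p_nf_n = f_np_na_np_nf_n$, and hence also by $f_na_nf_n = a_nf_n$. So $\theta(\bA) = \prod_\omega A_nf_n$.
\end{proof}

\section{The restriction on the index}

In this section $N \subset M$ is an extremal inclusion of $II_1$ factors of index $d$, with basis $(m_i)$. We will apply Proposition \ref{graphnorm} to the commutants of $M$ and $N$ in a matrix model.

\begin{lemma}\label{commutants}
Let $M \subset W$ be an embedding in a tracial von Neumann algebra. Put $\bA = M' \cap W$ and $\bB = N' \cap W$.
\begin{enumerate}
\item For $x \in \bB$ we have $E_\bA(x) = d^{-1}\sum m_ixm_i^*$.
\item Suppose that the embedding extends to $M_1$. Then for $x \in \bB$ we have $ex = d\,eE_\bA(ex)$ and $\|ex\|_2^2 = d\,\|E_\bA(ex)\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x \in W$ and $y \in M$. Expanding $ym_i$ and $m_j^*y$ in the basis gives
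\begin{equation}\label{commutator}
\Bigl[y,\sum_i m_ixm_i^*\Bigr] = \sum_{i,j} m_j\,[E_N(m_j^*ym_i),x]\,m_i^* .
\end{equation}
So the formula in (1) defines a unital $\bA$-bimodule map from $\bB$ to $\bA$. For $x \in \bB$, averaging over $U(N)$ and using \eqref{extremal} gives $\tau(x\sum m_i^*m_i) = d\,\tau(x)$. So this map preserves the trace, which proves (1).

For (2), note that $e \in \bB$. Then (1) gives
\[
d\,eE_\bA(ex) = \sum em_iexm_i^* = ex\sum E_N(m_i)m_i^* = ex .
\]
Multiplying by $x^*$ on the left and taking the trace gives the second identity.
\end{proof}

\begin{theorem}\label{restriction}
Let $M_1 \subset \U$ be a matrix model in which $N$ and $M$ have spectral gap. Suppose that the $\|\cdot\|_2$-closed convex hull of $\{ueu^* : u \in U(M' \cap \U)\}$ contains a scalar. Then $d \in \EE$.
\end{theorem}

\begin{proof}
By Theorem \ref{alt}, the algebras $\bA = M' \cap \U$ and $\bB = N' \cap \U$ are internal. By Lemma \ref{align}, the inclusion $\bA \subset \bB$ is an ultraproduct of finite-dimensional inclusions. The projection $e \in \bB$ satisfies condition (1) of Proposition \ref{graphnorm} by Lemma \ref{commutants}. It satisfies condition (2) because $E_{\bA' \cap \bB}$ is constant on the convex hull in the statement.
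\end{proof}

In a model of the symmetric enveloping algebra it is enough to check spectral gap for $M$.

\begin{lemma}\label{gapN}
In an expanding model $M \boxtimes M^{op} \subset \U$, the algebra $N$ has spectral gap.
\end{lemma}

\begin{proof}
Let $F \subset M$ witness the spectral gap of $M$. Let $F_0 \subset N$ consist of the elements $E_N(m_i^*)$ and $E_N(m_j^*ym_i)$ for $y \in F$. Fix $x \in \U$ and put $\eta = \sum_{y \in F_0}\|[y,x]\|_2$. We write $v \approx w$ if $\|v-w\|_2 \leq C\eta$ for a constant $C$ independent of $x$.

Let $(n_j)$ be a basis of $M^{op}$ over $N^{op}$, and put $w_j = xn_je$. Since $n_je$ commutes with $N$, we have $[y,w_j] \approx 0$ for $y \in F_0$. By \eqref{commutator}, the element $v_j = \sum_i m_iw_jm_i^*$ satisfies $[y,v_j] \approx 0$ for $y \in F$. Hence $v_j \approx E_{M' \cap \U}(v_j)$. Since $w_j = w_je$, we also have
\[
v_je = \sum_i m_iw_jE_N(m_i^*) \approx \sum_i m_iE_N(m_i^*)w_j = w_j .
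\]
Using $\sum n_jen_j^* = 1$, we conclude that
\[
x = \sum_j w_jn_j^* \approx \sum_j E_{M' \cap \U}(v_j)\,en_j^* \in N' \cap \U . \qedhere
\]
\end{proof}

\begin{corollary}\label{expanding}
If $M \boxtimes M^{op}$ has an expanding model, then $d \in \EE$.
\end{corollary}

\begin{proof}
Apply \eqref{extremal} to $N^{op} \subset M^{op}$. It shows that $d^{-1}$ lies in the closed convex hull of the conjugates of $e$ by unitaries of $M^{op} \subset M' \cap \U$. The result now follows from Lemma \ref{gapN} and Theorem \ref{restriction}.
\end{proof}

\begin{corollary}\label{rigid}
Suppose that $M$ has property (T). If either $M \boxtimes M^{op}$ or $M *_N (N \otimes L(\Z))$ is Connes embeddable, then $d \in \EE$. In particular, $d \notin (4,4.026)$.
\end{corollary}

\begin{proof}
Every matrix model of $M \boxtimes M^{op}$ is expanding, so the first case follows from Corollary \ref{expanding}.

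For the second case, write $M = \langle N,e_0\rangle$ as the basic construction of a subfactor $N_{-1} \subset N$. Property (T) passes to finite-index subfactors \cite{pop86}, so $N_{-1}$ and $N$ have spectral gap in any matrix model. The generator $v$ of $L(\Z)$ commutes with $N$. Since $E_N(e_0) = d^{-1}$, freeness implies that the elements $v^k(e_0-d^{-1})v^{-k}$ are pairwise orthogonal. So their averages tend to $0$, and Theorem \ref{restriction} applies to $N_{-1} \subset N$.
\end{proof}

\section{Expanding models}

In this section $N \subset M$ is Popa's subfactor of index $d \geq 4$. We will construct an expanding model of $S_d$ whenever $d \in \EE$.

Say that $N \subset M$ \emph{embeds nondegenerately} in an inclusion $\bN \subset \bM$ if there is an embedding $\iota : M \to \bM$ which satisfies $\iota \circ E_N = E_\bN \circ \iota$ and takes a basis to a basis.

\begin{lemma}\label{embed}
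Let $\bN \subset \bM \subset \bT$ be tracial von Neumann algebras, with $Q \subset \bM$ and $R_1 \subset \bT$. Assume that $\bN$ commutes with $R_1$, that $\bM$ commutes with $R_2$, and that $e_1xe_1 = E_\bN(x)e_1$ for $x \in \bM$. Let $X$ be the set of elements $y(e_1-d^{-1})y'$, where $y,y'$ are possibly empty words in $e_2,e_3,\dotsc$. Suppose that
\begin{equation}\label{free}
\tau(g_1x_1g_2x_2 \dotsm g_mx_m) = 0
\end{equation}
whenever $m \geq 1$, $g_1,\dotsc,g_m \in G \setminus \{1\}$, $x_1,\dotsc,x_{m-1} \in X$, and $x_m$ is a possibly empty word in $e_1,e_2,\dotsc$. Then $N \subset M$ embeds nondegenerately in $\bN \subset \bM$, by a map which is the identity on $Q$.
\end{lemma}

\begin{proof}
A reduced word in the Jones projections contains $e_1$ at most once. So $\alg(1,e_1,e_2,\dotsc)$ is spanned by $X$ and $\alg(1,e_2,e_3,\dotsc)$, and the latter algebra commutes with $G$. By induction on the number of letters from $G$, it follows that \eqref{free} determines the trace of every word in $G$ and the $e_i$. Since \eqref{free} holds in $(Q \otimes R_2) *_{R_2} R_1$, we obtain an embedding $\iota : M_\infty \to \bT$ which is the identity on $Q$ and $R_1$.

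Suppose that $x \in M$ and $\iota(x) \in \bM$. The element $c = \iota(E_N(x)) - E_\bN(\iota(x))$ commutes with the factor $R_1$ and satisfies $ce_1 = 0$, so $c = 0$. Thus $\{x \in M : \iota(x) \in \bM\}$ is invariant under $E_N$. By Theorem \ref{popa} it is all of $M$, and $\iota \circ E_N = E_\bN \circ \iota$.

Finally let $x \in \bM$, and put $c = x - \sum \iota(m_i)E_\bN(\iota(m_i)^*x)$. Since $\sum \iota(m_i)e_1\iota(m_i)^* = 1$, we have $ce_1 = 0$. Hence $ce_2 = d\,e_2ce_1e_2 = 0$. As $c$ commutes with the factor $R_2$, this gives $c = 0$.
\end{proof}

We will verify \eqref{free} with the following consequence of Voiculescu's asymptotic freeness theorem \cite{voi91,voi98}. Here $\tr$ denotes the normalized trace.

\begin{lemma}\label{random}
Let $(b_l)$ be a finite family of integers, tending to infinity with bounded ratios. Let $v_l \in U(b_l)$ be independent Haar unitaries. Fix indices $l_1,\dotsc,l_m$ and put $l_{m+1} = l_1$. Let $q_i$ be $b_{l_i} \times b_{l_i}$ matrices and $x_i$ be $b_{l_i} \times b_{l_{i+1}}$ matrices, all deterministic and uniformly bounded. Assume that $\tr(q_i) \to 0$ for all $i$, and that $\tr(x_i) \to 0$ whenever $i<m$ and $l_i = l_{i+1}$. Put $\hat q_i = v_{l_i}q_iv_{l_i}^*$. Then $\tr(\hat q_1x_1 \dotsm \hat q_mx_m) \to 0$ in probability.
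\end{lemma}

\begin{proof}
We use induction on $m$. Let $1 = i_1 < \dotsb < i_r \leq m$ be the positions $i$ with $l_i = l_1$, and write the product as $\hat q_{i_1}w_1 \dotsm \hat q_{i_r}w_r$. The matrices $w_j$ are independent of $v_{l_1}$.

We claim that $\tr(w_j) \to 0$ in probability for $j<r$. If $w_j$ is a single $x_i$, this holds by assumption. Otherwise $w_j = x_i\hat q_{i+1}x_{i+1}\dotsm \hat q_{i'}x_{i'}$, and its trace is a bounded multiple of
\[
\tr\bigl(\hat q_{i+1}x_{i+1} \dotsm \hat q_{i'}(x_{i'}x_i)\bigr).
\]
This tends to $0$ by induction, which proves the claim.

Now write $w_r$ as the sum of a scalar and a matrix of trace zero. Both resulting words alternate between asymptotically centered elements of the two families $(\hat q_{i_j})$ and $(w_j)$. Conditionally on the $v_l$ with $l \neq l_1$, Voiculescu's theorem shows that their traces tend to $0$.
\end{proof}

\begin{proposition}\label{model}
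If $d \geq 4$ belongs to $\EE$, then $S_d$ has an expanding model.
\end{proposition}

\begin{proof}
Choose finite connected bipartite graphs $\Lambda_n$ with $d_n = \|\Lambda_n\|^2 \to d$. We first fix $n$, and construct a model depending on a parameter $r \to \infty$.

Let $t$ be a Perron--Frobenius eigenvector of $\Lambda_n^t\Lambda_n$, and let $s = \Lambda_nt$. Let $A \subset B$ be the inclusion with matrix $\Lambda_n$ and sizes $a_k = \lfloor rs_k \rfloor$. Give it the Markov trace, whose weights are a common multiple of $s$ and $t$. Let $A \subset B \subset B^1 \subset \dotsb \subset B^n$ be the Jones tower, with Jones projections $e_1,\dotsc,e_n$ of parameter $d_n^{-1}$. Since $b_l/r \to d_nt_l$, we have $\|h - d_n\| \to 0$. By Lemma \ref{haar},
\begin{equation}\label{twirl}
\Bigl\| \int_{U(B)} ue_1u^*\,du - d_n^{-1} \Bigr\| \longrightarrow 0 .
\end{equation}

For a prime $p$, the group $G$ acts $2$-transitively on the projective plane over $\mathbb F_p$. The orthogonal complement of the constant functions is therefore an irreducible representation of dimension $p^2+p$. A fixed $g \neq 1$ has at most $p+2$ fixed points once $p$ is large, so its normalized character tends to $0$. By the prime number theorem, we can choose distinct primes $p_l$ with $p_l^2+p_l \leq b_l$ and $(p_l^2+p_l)/b_l \to 1$. Adding trivial summands, we obtain a homomorphism $\pi : G \to U(B)$.

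Let $v$ be a Haar random unitary in $B$, and put $\sigma = v\pi(\cdot)v^*$. The irreducible representations chosen above are pairwise inequivalent. So for every $v$ we have
\begin{equation}\label{corner}
\sigma(G)'' \supset zBz, \qquad \text{where $z \in B$ is a projection with } \tau(z) \to 1 .
\end{equation}

Consider an expression as in \eqref{free} which involves only $e_1,\dotsc,e_n$. Replace $g_i$ by $\sigma(g_i)$ and $d$ by $d_n$. We claim that it tends to $0$ in probability as $r \to \infty$. Each simple summand of $B^n$ acts on a direct sum of the $B$-modules $\C^{b_l}$, with multiplicities independent of $r$. Expanding in blocks, we get a fixed number of terms of the form treated in Lemma \ref{random}, with bounded coefficients. Since $e_2,\dotsc,e_n$ commute with $B$, \eqref{twirl} shows that the average of $y(e_1-d_n^{-1})y'$ over $U(B)$ tends to $0$ in norm. So each of its blocks joining two copies of the same $\C^{b_l}$ has normalized trace tending to $0$. The hypotheses of Lemma \ref{random} therefore hold, which proves the claim.

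We also note that a minimal projection in the $k$-th summand of $B^1 \subset \mathcal B(L^2(B))$ has rank $a_k$, while its Markov trace is proportional to $s_k$. So on $B^1$, the density of the normalized trace of $\mathcal B(L^2(B))$ with respect to the Markov trace tends to $1$ in norm.

Now enumerate the expressions \eqref{free}. For each $n$, choose $r$ and $v$ so that the following hold:
\begin{itemize}
\item those of the first $n$ expressions which involve only $e_1,\dotsc,e_n$ have absolute value less than $1/n$;
\item $\tau(z) > 1-1/n$;
\item the density above is within $1/n$ of $1$.
\end{itemize}
Denote the resulting objects by $A_n$, $B_n$, $B_n^k$ and $\sigma_n$, and put
\[
\bN = \prod_\omega A_n, \qquad \bM = \prod_\omega B_n, \qquad \bT = \prod_\omega B_n^n .
\]
Since $d_n \to d$, the Jones projections generate a copy of $R_1$ in $\bT$. The homomorphism $(\sigma_n)$ satisfies \eqref{free}, and in particular it generates a copy of $Q$ in $\bM$. By Lemma \ref{embed}, $N \subset M$ embeds nondegenerately in $\bN \subset \bM$.

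Let $\U = \prod_\omega \mathcal B(L^2(B_n))$. By our choice of densities, $\prod_\omega B_n^1$ embeds in $\U$. So $M$ and $e = (e_{A_n})$ generate a copy of $M_1$ in $\U$. Let $J_n$ be the canonical conjugation of $L^2(B_n)$. The anti-automorphism $(x_n) \mapsto (J_nx_n^*J_n)$ of $\U$ fixes $e$, and carries $M$ to an algebra commuting with $\bM$. We therefore have a symmetric pair in $\U$. By Lemma \ref{unique} it gives a matrix model of $S_d$.

It remains to check that $M$ has spectral gap. By \eqref{corner} we have $\prod_\omega \sigma_n(G)'' = \bM$. Hence $\prod_\omega \sigma_n(G)' \subset M' \cap \U$, where the commutants on the left are taken in $\mathcal B(L^2(B_n))$. Since $G$ has property (T), there are a finite set $F \subset G$ and a constant $\kappa$, independent of $n$, such that
\[
\|x - E_{\sigma_n(G)'}(x)\|_2 \leq \kappa\sum_{g \in F}\|[\sigma_n(g),x]\|_2 \qquad \text{for all } x \in \mathcal B(L^2(B_n)).
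\]
Passing to the limit along $\omega$ shows that $F \subset Q \subset M$ witnesses the spectral gap.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For a real number $d \geq 4$ the following are equivalent:
\begin{enumerate}
\item $d$ is the squared norm of a bipartite graph.
\item The symmetric enveloping algebra $S_d$ of Popa's irreducible subfactor of index $d$ has an expanding model.
\item Some extremal subfactor of index $d$ has a symmetric enveloping algebra with an expanding model.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{model} shows that (1) implies (2), and (2) clearly implies (3). Corollary \ref{expanding} shows that (3) implies (1).
\end{proof}

\begin{remark}
The factors used in Proposition \ref{model} contain the property (T) factor $Q$, but we do not claim that they have property (T). We do not know whether every point of $\EE$ occurs under the hypotheses of Corollary \ref{rigid}.
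\end{remark}

\section{Hyperfinite subfactors}

In this section we relate the algebras $S_d$ to Popa's conjecture. We use two results from \cite{pop14}.
\begin{itemize}
\item[(a)] If $P$ is a separable hyperfinite subfactor of a $II_1$ factor $T$, then $(P' \cap T^\omega)' \cap T^\omega = P$. In particular $P' \cap T^\omega$ is a $II_1$ factor.
\item[(b)] Let $P \subset T_n$ be $II_1$ factors with $P' \cap T_n$ finite-dimensional, and let $\bT = \prod_\omega T_n$. Let $Y \subset \bT$ be a countable set orthogonal to $(P^\omega)' \cap \bT$. Then there is a Haar unitary $v \in P^\omega$ such that every alternating word in elements of $Y$ and nonzero powers of $v$ is orthogonal to $(P^\omega)' \cap \bT$.
\end{itemize}

\begin{lemma}\label{ultra}
Let $P_{-1} \subset P$ be an irreducible inclusion of $II_1$ factors of index $d \geq 4$. Then Popa's subfactor of index $d$ embeds nondegenerately in $P_{-1}^\omega \subset P^\omega$.
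\end{lemma}

\begin{proof}
Let $T_n$ be the $n$-th algebra in the Jones tower of $P_{-1} \subset P$. Since $G$ is residually finite, $Q$ embeds in $P^\omega$. By \eqref{extremal}, the set $X$ of Lemma \ref{embed} is orthogonal to $(P^\omega)' \cap \bT$. The same is true of $G \setminus \{1\}$, since $P^\omega$ is a factor.

Apply (b) to $Y = X \cup (G \setminus \{1\})$. The last letter $x_m$ in \eqref{free} lies in the span of $X$ and $R_2 \subset (P^\omega)'$. So \eqref{free} holds for $vQv^*$, and Lemma \ref{embed} applies.
\end{proof}

\begin{proposition}\label{hyperfinite}
If $d \geq 4$ is the index of an irreducible subfactor of $R$, then $S_d$ is Connes embeddable.
\end{proposition}

\begin{proof}
Let $P_{-1} \subset P$ be such a subfactor, let $T = \langle P,e\rangle$, and let $W = T^\omega$. By (a), the algebras
\[
\bC = T' \cap W \ \subset\ \bA = P' \cap W \ \subset\ \bB = P_{-1}' \cap W
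\]
are $II_1$ factors, and $\bC' \cap \bA = T \cap P' = \C$.

Let $(m_i)$ be a basis of $P$ over $P_{-1}$. Then $(d^{1/2}m_ie)$ is a basis of $T$ over $P$. For $x \in \bA$, Lemma \ref{commutants}(1) gives
\[
E_\bC(x)e = \sum m_i\,exe\,m_i^*e = \sum m_iE_{P_{-1}}(m_i^*)\,exe = exe .
\]
By Lemma \ref{commutants}(2), the span of $\bA e\bA$ is a two-sided ideal of the $II_1$ factor $\bB$, so it equals $\bB$. Thus $\bB = \langle \bA,e\rangle$ is the basic construction of $\bC \subset \bA$. So the latter is an irreducible inclusion of index $\tau(e)^{-1} = d$.

Let $N \subset M$ be Popa's subfactor of index $d$. Apply Lemma \ref{ultra} to $P_{-1} \subset P$ and to $\bC^{op} \subset \bA^{op}$. We obtain commuting copies $M \subset P^\omega$ and $M^{op} \subset \bA^\omega$, and $e$ is a Jones projection for each of them. This is a symmetric pair in $W^\omega$, so $S_d$ embeds in $W^\omega$ by Lemma \ref{unique}. Since $W^\omega$ is an iterated ultrapower of a hyperfinite factor, its separable subalgebras are Connes embeddable.
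\end{proof}

\begin{corollary}
If $S_d$ fails to be Connes embeddable for every $d \in (4,2+\sqrt5) \setminus \EE$, then every irreducible finite-index subfactor of $R$ has index in $\EE$. \qed
\end{corollary}

By Theorem \ref{main}, these algebras have no expanding models. Whether they have any matrix model remains open.

\end{document}
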